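\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\T}{\mathbf T}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\HH}{\mathbf H}
\newcommand{\Fld}{\mathrm{Fld}}
\newcommand{\Ess}{\mathrm{Ess}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Spt}{\mathrm{Spt}}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\Lau}{\mathrm{Lau}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\rig}{\mathrm{rig}}
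\newcommand{\nis}{\mathrm{nis}}
\newcommand{\lt}{\langle t\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Cofib}{Cofib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\title{Motivic infinite loop spaces and their points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a recognition principle for motivic spectra with finite coefficients in which only fields appear. Over a perfect field $k$, a motivic spectrum that is torsion prime to the characteristic gives a sequence of functors $X_n$ from extensions of $k$ to pointed spaces, together with fiber sequences $X_n(K)\to X_{n+1}(K)\to X_{n+1}(K\lt)$, where $K\lt$ is the field of algebraic Laurent series. We show that this construction is fully faithful. For connective spectra, and for all spectra in a stable variant, we describe its image by conditions on the individual homotopy groups. In particular, specializations, residues and framed transfers are determined by these data, with all their coherences. We also express the Chow groups of the classifying space of a linear algebraic group as higher derived cohomological invariants.
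\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

What must be added to the field-valued points of a motivic spectrum in order to recover it? We prove that, with finite coefficients, nothing must be added. We begin with the two existing descriptions that lead to this question.

\subsection{Two descriptions of motivic spectra}

\subsubsection{}
Let $k$ be a perfect field. Elmanto, Hoyois, Khan, Sosnilo and Yakerson identify very effective motivic spectra over $k$ with grouplike motivic spaces carrying framed transfers \cite[Theorem 3.5.14]{EHKSY}. An object is then specified by a space for every smooth scheme, a pullback for every morphism, a transfer for every framed finite syntomic morphism, and coherences among all of these.

\subsubsection{}
For the heart of the homotopy $t$-structure on $\SH(k)$, which is Morel's category of \emph{homotopy modules}, smooth schemes can be replaced by fields. Déglise \cite{Deg} identifies the orientable homotopy modules with Rost's cycle modules \cite{Rost}, and Feld \cite{Feld} identifies all homotopy modules with Milnor--Witt cycle modules. These are graded functors on fields, equipped with transfers, residues and an action of symbols.

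\subsubsection{}\label{par:notfull}
Beyond the heart, Morel's theorems show that fields detect equivalences. They do not in general detect morphisms, because restriction to fields breaks a scheme into the disjoint union of its points. For example, every morphism of sheaves $\Gm\to\Z$ is constant, whereas a natural map $K^\times\to\Z$ is an arbitrary function on the points of the scheme $\Gm$.

\subsection{The recognition principle on fields}

\subsubsection{}\label{par:laurent}
Let $\Fld_k$ be the category of finitely generated extensions of $k$ and $k$-embeddings. Functors on $\Fld_k$ are extended to all extensions of $k$ by filtered colimits. Write $K\{t\}$ for the henselization of $K[t]$ at $(t)$ and $K\lt$ for its fraction field. If $X$ is a functor from $\Fld_k$ to pointed spaces or to spectra, put
\[
(\Omega_tX)(K)=\Fib\bigl(X(K)\to X(K\lt)\bigr).
\]
A \emph{Laurent spectrum} is a sequence $(X_n)_{n\geq0}$ of such functors with equivalences $X_n\simeq\Omega_tX_{n+1}$. Laurent spectra form $\infty$-categories $\Lau(k,\Spc_*)$ and $\Lau(k,\Spt)$. Their definition involves no topology, no homotopy invariance and no correspondences.

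We call a motivic spectrum or a homotopy module \emph{torsion} if its homotopy sheaves are torsion of order invertible in $k$. Let $\SH(k)_\tors\subset\SH(k)$ be the full subcategory of torsion spectra. For a prime $\ell\neq\operatorname{char}k$, completion identifies its $\ell$-primary part with the $\infty$-category of $\ell$-complete motivic spectra. By the rigidity theorem, a torsion spectrum $E$ defines a Laurent spectrum $\rho E$ with
\[
(\rho E)_n(K)=(\Omega^\infty_\T\Sigma^n_\T E)(K),\qquad \T=\A^1/(\A^1-0).
\]
There is an analogous construction with values in spectra.

Say that a functor $\Fld_k\to\Ab$ is \emph{of cycle type} if it is isomorphic to the degree $0$ part of some torsion homotopy module, or equivalently of some torsion Milnor--Witt cycle module. This is a property of the functor: no such module is chosen.

\begin{thm}[Recognition on Fields; see Theorems \ref{thm:ff} and \ref{thm:image}]\label{thm:main}
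Let $k$ be a perfect field.
\begin{enumerate}
\item[(i)] The functor $\rho\colon\SH(k)_\tors\to\Lau(k,\Spc_*)$ is fully faithful.
\item[(ii)] It identifies the connective torsion spectra with the Laurent spectra $(X_n)$ such that, for $n\geq2$, the spaces $X_n(K)$ are $(n-1)$-connected and the functors $\pi_iX_n$, $i\geq n$, are of cycle type.
\item[(iii)] The functor $\rho\colon\SH(k)_\tors\to\Lau(k,\Spt)$ is an equivalence onto the full subcategory of those $(X_n)$ for which all $\pi_iX_n$ are of cycle type.
\end{enumerate}
\end{thm}

Thus the $k$-invariants and the bonding maps of a motivic spectrum may be prescribed on fields alone. They are then compatible, in an essentially unique way, with all the structure listed in \cite{EHKSY}.

\begin{rem}
Suppose that $\operatorname{char}k=0$, and let $G$ be the automorphism group of an algebraically closed extension of $k$ of infinite transcendence degree. Then $\Fld_k^{\mathrm{op}}$ is equivalent to the category of orbits $G/G_K$, where $G_K$ fixes a finitely generated subfield $K$ pointwise. In this language, Theorem~\ref{thm:main} places $\ell$-adic stable motivic homotopy theory inside the equivariant homotopy theory of $G$. It may be compared with \cite[\S5.4]{EHKSY}, which constructs a functor in the other direction, out of Galois-equivariant spectra.
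\end{rem}

\subsection{Rigid presheaves}

\subsubsection{}
A presheaf $M$ on $\Sm_k$ is \emph{rigid} if $M(\mathcal O^h_{X,x})\to M(\kappa(x))$ is an equivalence for every point $x$ of every smooth $k$-scheme $X$. Write $\rho M$ for the restriction of $M$ to fields. The main step toward Theorem~\ref{thm:main} is the following.

\begin{thm}[Corollary \ref{cor:maps}]\label{thm:intro-maps}
Let $M$ be a rigid presheaf of spaces on $\Sm_k$. Let $Y$ be a pointed simply connected motivic space, or the infinite loop space of a motivic $S^1$-spectrum. Then
\[
\Maps(M,Y)\longrightarrow\Maps(\rho M,\rho Y)
\]
is an equivalence.
\end{thm}

There is no rigidity or torsion assumption on $Y$.

\subsubsection{}
Rigidity says that the stalks of $M$ are values on fields. It does not say why maps of stalks should glue, and the category of fields contains no specialization maps with which to glue them. We show instead that the space of ways to define a section of $M$ over a subfield is locally contractible. Given finitely many subfields, we adjoin a generic point infinitesimally close to the given point. Being generic, the new point is independent of each subfield, so together they generate a field. Being infinitesimally close, it carries the same value of $M$. It therefore serves as the apex of a cone.

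Adjoining this point is not a Nisnevich-local operation. The other half of the proof shows that motivic cohomology theories nevertheless satisfy descent along it.

\subsubsection{}
The same method applies to classifying stacks, with integral coefficients. If $G$ is a smooth affine algebraic group over $k$, we obtain
\[
\mathrm{CH}^n(BG)\simeq{\lim_{(K,P)}}^{\!n}\,K^M_n(K),
\]
where the derived limit is taken over the category of $G$-torsors $P$ over fields $K\in\Fld_k$ (Theorem~\ref{thm:BG}).

\subsubsection{}
The closest precedent for our argument is the theory of cohomological invariants. Rost showed that an invariant of torsors over fields automatically commutes with specialization, and Totaro identified invariants with unramified classes on $BG$ \cite[Part I, \S11 and Appendix C]{GMS}; see \cite{Pir} for more general stacks. These are statements about $H^0$. Rovinsky initiated the study of motives through automorphism groups of universal domains \cite{Rov}, and Jannsen and Rovinsky related smooth representations of these groups to sheaves \cite{JR}. The use of generic points to contract a construction goes back at least to Weil's theorem on birational group laws. The rigidity theorem that we need is due to Ananyevskiy and Druzhinin \cite{AD}, following Suslin, Gabber and Suslin--Voevodsky. Their proof uses framed correspondences.

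\subsubsection{}
Our theorem does not describe all of $\SH(k)$, and so it does not replace the integral theorem of \cite{EHKSY}. We prove it for all rigid spectra. In characteristic zero these are exactly the spectra with vanishing rational motive (Proposition~\ref{prop:sharp}). We obtain an integral comparison of mapping spaces for cellular spectra (Corollary~\ref{cor:cellular}), but we prove no such result for general rational motives, or for $p$-torsion spectra in characteristic $p$.

\subsection{Outline of the paper}
In Section~\ref{sec:covers} we introduce generic covers and prove descent for them. In Section~\ref{sec:fields} we prove the moving lemma for rigid presheaves and deduce Theorem~\ref{thm:intro-maps}. Section~\ref{sec:recognition} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:applications} contains the applications.

\subsection{Conventions and notation}

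The field $k$ is perfect throughout. We use $\infty$-categories as in \cite{HTT}. We write $\HH(k)$, $\SH^{S^1}(k)$ and $\SH(k)$ for motivic spaces, motivic $S^1$-spectra and motivic spectra, and $\omega^\infty\colon\SH(k)\to\SH^{S^1}(k)$ for the forgetful functor. Homotopy sheaves, connectivity and cohomology refer to the Nisnevich topology. Presheaves on $\Sm_k$ are extended to ind-smooth $k$-algebras so as to preserve filtered colimits.

We use the following results of Morel and Morel--Voevodsky \cite{Mor04,Mor05,Mor12,MV}.
\begin{enumerate}
\item[(M1)] The homotopy sheaves of a motivic $S^1$-spectrum are strictly $\A^1$-invariant, as are the sheaves $\pi_i$, $i\geq2$, of a pointed motivic space.
\item[(M2)] If $A$ is strictly $\A^1$-invariant, so are its contractions $A_{-c}$. If $Y$ is a motivic $S^1$-spectrum or a pointed simply connected motivic space, then $\pi_i\Omega_\T Y\simeq(\pi_{i+1}Y)_{-1}$.
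\item[(M3)] Let $Z\subset V$ be a closed immersion of smooth $k$-schemes with trivialized normal bundle of rank $c$, and let $A$ be strictly $\A^1$-invariant. Homotopy purity gives
\[
R\Gamma_{Z\times_VV'}(V',A)\simeq R\Gamma(Z\times_VV',A_{-c})[-c],
\]
naturally in the smooth $V$-scheme $V'$.
\end{enumerate}
We also use that the Nisnevich cohomological dimension of a smooth scheme is at most its dimension.

\section{Generic covers}\label{sec:covers}

In this section we define a Grothendieck topology in which one may adjoin the generic point of a pointed smooth scheme. We prove that the cohomology of strictly $\A^1$-invariant sheaves satisfies descent for it.

\subsection{The generic topology}

\subsubsection{}
Let $\Ess_k$ be the category of spectra of localizations of smooth $k$-algebras, with all $k$-morphisms. It is essentially small. It contains $\Spec K$ for $K\in\Fld_k$, since $k$ is perfect. If $T\in\Ess_k$, then every localization of a smooth affine $T$-scheme is in $\Ess_k$. Our extension of a presheaf on $\Sm_k$ to $\Ess_k$ is its left Kan extension from smooth affine schemes.

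\begin{defn}
Let $T\in\Ess_k$, and let $W\to T$ be a smooth affine morphism with connected fibers that admits a section. Its fibers are then geometrically integral. A function on $W$ is \emph{primitive} if its restriction to each fiber is nonzero. A \emph{generic cover} is a morphism $W[\Sigma^{-1}]\to T$, where $\Sigma$ is a multiplicative set of primitive functions. We write $W^\circ$ for the localization at all primitive functions.

The \emph{generic topology} on $\Ess_k$ is generated by the Nisnevich covers and the generic covers.
\end{defn}

Both classes of covers are stable under base change. The section of $W$ need not lift to $W^\circ$. The following lemma is the reason for introducing $W^\circ$.

\begin{lem}\label{lem:generic-point}
Let $f$ be a primitive function on $W$, let $Z$ be an integral affine $k$-scheme, and let $W[1/f]\to Z$ be a morphism that is dominant on each fiber of $W[1/f]\to T$. Then $W^\circ\to Z$ factors through the generic point of $Z$.
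\end{lem}

\begin{proof}
A nonzero function on $Z$ pulls back to $g/f^m$ with $g$ primitive. It is therefore invertible on $W^\circ$.
\end{proof}

\subsection{Descent}

\begin{prop}\label{prop:descent}
Let $A$ be a strictly $\A^1$-invariant sheaf on $\Sm_k$. Then $R\Gamma(-,A)$ is a sheaf on $\Ess_k$ for the generic topology. Hence so is the Eilenberg--Mac Lane space $K(A,n)$ for every $n\geq0$.
\end{prop}

\begin{proof}
Since the generating covers are stable under base change, it suffices to prove \v Cech descent for them \cite[Appendix C]{Hoy}. All complexes below lie in cohomological degrees $\geq-1$, so totalizations commute with filtered colimits. Nisnevich descent on $\Ess_k$ thus follows by spreading out. For a generic cover, we are likewise reduced to proving descent along $U=W[1/f]\to T$, with $f$ primitive.

For $S\to T$ in $\Ess_k$ and $B$ strictly $\A^1$-invariant, put
\[
D(S,B)=\Cofib\bigl(R\Gamma(S,B)\to\Tot R\Gamma(\check C_\bullet(U_S/S),B)\bigr).
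\]
We claim that $D(S,B)$ has a finite filtration with graded pieces
\[
\bigoplus_{s\in S^{(c)}}D(\Spec\kappa(s),B_{-c})[-c],\qquad c\geq0.\tag{$*$}
\]
Write $S$ as a localization of a smooth affine scheme $S_0$ over which $U_S$ extends to a smooth scheme. The formula for $D$ then makes sense for all smooth subschemes of $S_0$. Filter $D(S_0,B)$ by codimension of support. The $c$-th graded piece is the colimit of
\[
\Fib\bigl(D(S_0-Z',B)\to D(S_0-Z,B)\bigr)
\]
over the pairs of closed subsets $Z'\subset Z$ with $Z$ of codimension $\geq c$ and $Z'$ of codimension $\geq c+1$. As $k$ is perfect, we may restrict to pairs for which $Z-Z'$ is smooth of pure codimension $c$ with trivial normal bundle. Applying (M3) to the augmented \v Cech nerve identifies this fiber with $D(Z-Z',B_{-c})[-c]$. The colimit is $(*)$ for $S_0$. Passing to the colimit over the open neighborhoods of $S$ proves the claim.

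It now suffices to show that $D(\Spec L,B)=0$ for all $B$ and all $\Spec L\to T$ with $L\in\Fld_k$. Suppose not, and choose $L$, $B$ and $n$ with $H^nD(\Spec L,B)\neq0$ and $n$ minimal among all such choices. Apply $(*)$ to the integral scheme $S=W_L$. Its generic point lies in $U_L$. Hence $U$ has a point over the function field of $W_L$, the corresponding \v Cech nerve is split, and the piece $c=0$ vanishes. By minimality, the pieces with $c\geq1$ lie in degrees $\geq n+1$. Thus $H^nD(W_L,B)=0$. But $W_L$ has an $L$-point, so $D(\Spec L,B)$ is a retract of $D(W_L,B)$. This is a contradiction.
\end{proof}

\section{Restriction to fields}\label{sec:fields}

In \S\ref{ss:movable} we give a local condition on a presheaf which implies that maps out of it can be computed on fields. In \S\ref{ss:moving} we verify this condition for rigid presheaves.

\subsection{Movable presheaves}\label{ss:movable}

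\subsubsection{}
Let $M$ be a presheaf of spaces on $\Sm_k$. Denote by $M^\flat$ the left Kan extension of $\rho M$ to $\Ess_k$. For $T\neq\varnothing$ we have
\[
M^\flat(T)=\colim_{K\subset\mathcal O(T)}M(K),
\]
where the colimit is over the poset of subfields of $\mathcal O(T)$ that are finitely generated over $k$. This poset is usually not filtered. For $\alpha\in M(T)$, let $\Phi(T,\alpha)$ be the fiber over $\alpha$ of the counit $M^\flat(T)\to M(T)$. It is the space of ways to define $\alpha$ over a subfield.

\begin{defn}
The presheaf $M$ is \emph{movable} if the following holds. For every connected nonempty $T\in\Ess_k$, every $\alpha\in M(T)$ and every map $C\to\Phi(T,\alpha)$ from a finite, possibly empty, space, there is a cover $\{T_j\to T\}$ in the generic topology such that each composite $C\to\Phi(T_j,\alpha)$ factors through a contractible space.
\end{defn}

\subsubsection{}\label{par:simple}
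Call a motivic space $Y$ \emph{simple} if it is the limit of a tower $(Y_n)_{n\geq-1}$ in which $Y_{-1}=*$ and $Y_n$ is the fiber of a map $Y_{n-1}\to K(A_n,n+1)$, with $A_n$ strictly $\A^1$-invariant. By (M1) and the convergence of Postnikov towers, pointed simply connected motivic spaces are simple. So are the infinite loop spaces of motivic $S^1$-spectra.

For such a tower and a smooth scheme $V$ of dimension $\leq d$, the connectivity of $Y(V)\to Y_n(V)$ tends to infinity with $n$, at a rate depending only on $d$. Consequently the limit of the tower commutes with evaluation at fields in $\Fld_k$ and at henselizations of smooth schemes.

\begin{prop}\label{prop:criterion}
If $M$ is movable and $Y$ is simple, then $\Maps(M,Y)\to\Maps(\rho M,\rho Y)$ is an equivalence.
\end{prop}

\begin{proof}
By \ref{par:simple} we may assume that $Y=K(A,n)$. Since $Y$ is a Zariski sheaf, maps to it can be computed on affine schemes. By the universal property of left Kan extension, the map in question is therefore
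\[
\Maps_{\Ess_k}(M,Y)\longrightarrow\Maps_{\Ess_k}(M^\flat,Y).
\]
Take $C=S^{m-1}$, for all $m\geq0$, in the definition of movability. It follows that $M^\flat\to M$ and all its iterated diagonals are effective epimorphisms after sheafification for the generic topology. Thus the sheafified map is $\infty$-connective. By Proposition~\ref{prop:descent}, $Y$ is a sheaf for this topology. It is truncated, hence hypercomplete \cite[Lemma 6.5.2.9]{HTT}, and so it is local with respect to this map.
\end{proof}

\subsection{The moving lemma}\label{ss:moving}

\subsubsection{}
By a \emph{neighborhood} of a point $x\in X$ we mean a connected affine étale $X$-scheme with a chosen point over $x$ having residue field $\kappa(x)$. A pointed map from a connected scheme to $X$ has at most one pointed lift to a given neighborhood. All the diagrams of neighborhoods below commute for this reason.

\begin{thm}\label{thm:moving}
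Every rigid presheaf of spaces on $\Sm_k$ is movable.
\end{thm}

\begin{proof}
Let $M$ be rigid, and let $T$, $\alpha$ and $C\to\Phi(T,\alpha)$ be given. Since $C$ is compact, the map factors through
\[
\Phi_I=\Fib_\alpha\Bigl(\colim_{K\in I}M(K)\to M(T)\Bigr)
\]
for some finite poset $I$ of subfields of $\mathcal O(T)$. We may assume that $k\in I$, so that $I$ has a least element. Fix a point $s\in T$. We will find a neighborhood $T'$ of $s$ and a generic cover $W^\circ\to T'$ such that $C\to\Phi(W^\circ,\alpha)$ factors through a contractible space. As $s$ varies, the schemes $T'$ form a Nisnevich cover of $T$, so this will prove the theorem.

\emph{Step 1: a second copy of the point.}
Write $T$ as a localization of a smooth affine $k$-scheme $X$. For $K\in I$, the inclusion $K\subset\mathcal O(T)$ and the map $T\to X$ define a morphism $T\to X_K=\Spec K\times X$. Let $x_K$ be the image of $s$. Let $x_T\in T\times X$ be the image of $s$ under the graph of $T\to X$. All these points have residue field $\kappa(s)$, because the image of $s$ in $X$ does.

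Let $H_K$ be the henselization of $X_K$ at $x_K$, and let $H$ be that of $T\times X$ at $x_T$. Each is the henselization of a smooth $k$-scheme at a point. For $K\subset L$ there are local morphisms $H\to H_L\to H_K$ inducing the identity on $\kappa(s)$. By rigidity, $M$ takes them to equivalences. Since $I$ is weakly contractible, we obtain
\[
\colim_{K\in I}M(H_K)\xrightarrow{\ \sim\ }M(H).\tag{$**$}
\]

\emph{Step 2: finite approximations.}
Consider systems $\nu$ consisting of:
\begin{enumerate}
\item[(a)] neighborhoods $U_K$ of $x_K$, for $K\in I$, such that $U_L\to X_K$ lifts to a pointed map $U_L\to U_K$ whenever $K\subset L$;
\item[(b)] a neighborhood $T'$ of $s$;
\item[(c)] a neighborhood $W$ of the point of $T'\times X$ determined by $x_T$, such that the graph $T'\to T'\times X$ lifts to a pointed map $T'\to W$, the fibers of $W\to T'$ are connected, and each $W\to X_K$ lifts to a pointed map $W\to U_K$.
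\end{enumerate}
Any finite collection of neighborhoods of the points $x_K$, $s$ and $x_T$ is refined by such a system. Indeed, first choose the $U_K$, in an order compatible with inclusion. Next choose a neighborhood $W_1$ of $x_T$ that maps to all $U_K$ and refines the given ones. Then choose a sufficiently small $T'$ over which the graph lifts to $W_1$. The smooth morphism $W_1\times_TT'\to T'$ now has a section. The union of the connected components of its fibers that meet the section is open \cite[Corollaire 15.6.5]{EGA}. Take an affine open neighborhood of the base point in this union, and shrink $T'$ until the section lands in it. The resulting scheme $W$ has irreducible fibers over $T'$ and satisfies (c).

It follows that the systems $\nu$ are cofiltered under refinement, with $\lim U_K=H_K$ and $\lim W=H$. Pull $\alpha$ back along $W\to T'\to T$, and put
\[
\Phi_\nu=\Fib_\alpha\Bigl(\colim_{K\in I}M(U_K)\to M(W)\Bigr).
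\]
The projections $U_K\to\Spec K$ and $W\to T$ induce compatible maps $\Phi_I\to\Phi_\nu$. By $(**)$, the space $\colim_\nu\Phi_\nu$ is contractible. Hence, for some $\nu$, the composite $C\to\Phi_I\to\Phi_\nu$ extends over the cone on $C$. Fix such a $\nu$.

\emph{Step 3: return to fields.}
Let $s'$ be any point of $T'$. The fiber $W_{s'}$ is nonempty and étale over $X_{\kappa(s')}$, which is flat over $X_K$. Since $U_K\to X_K$ is étale, the morphism $W_{s'}\to U_K$ is flat, hence dominant. By Lemma~\ref{lem:generic-point}, the function field $k(U_K)$ embeds in $\mathcal O(W^\circ)$. We thus have morphisms
\[
W^\circ\to\Spec k(U_K)\to U_K\to\Spec K,
\]
natural in $K\in I$. They induce a commutative diagram
\[
\begin{tikzcd}[column sep=small]
\colim_IM(K)\ar{r}\ar{d}&\colim_IM(U_K)\ar{r}\ar{d}&\colim_IM(k(U_K))\ar{r}&M^\flat(W^\circ)\ar{d}\\
M(T)\ar{r}&M(W)\ar{rr}&&M(W^\circ).
\end{tikzcd}
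\]
The inclusions $K\subset k(U_K)$ form a natural transformation in the poset of subfields of $\mathcal O(W^\circ)$. The top composite is therefore homotopic, over $M(W^\circ)$, to the canonical map. Taking fibers over $\alpha$, we find that the canonical map $\Phi_I\to\Phi(W^\circ,\alpha)$ factors through $\Phi_\nu$. Its restriction to $C$ thus extends over the cone on $C$.
\end{proof}

\begin{cor}\label{cor:maps}
The map $\Maps(M,Y)\to\Maps(\rho M,\rho Y)$ is an equivalence in each of the following cases:
\begin{enumerate}
\item[(i)] $M$ is a rigid presheaf of spaces and $Y$ is a simple motivic space;
\item[(ii)] the same, with base points and pointed maps;
\item[(iii)] $M$ is a rigid presheaf of spectra and $Y\in\SH^{S^1}(k)$.
\end{enumerate}
\end{cor}

\begin{proof}
Assertion (i) combines Proposition~\ref{prop:criterion} and Theorem~\ref{thm:moving}. The terminal presheaf is rigid, so (ii) follows by taking fibers. For (iii), write both sides as limits of the pointed mapping spaces between the spaces $\Omega^\infty\Sigma^n$ of the two spectra, and apply (ii).
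\end{proof}

\section{The recognition principle}\label{sec:recognition}

In this section we prove Theorem~\ref{thm:main}, in the greater generality of rigid motivic spectra. We discuss these in \S\ref{ss:rigid}, prove full faithfulness in \S\ref{ss:ff}, and determine the image in \S\ref{ss:image}.

\subsection{Rigid motivic spectra}\label{ss:rigid}

\subsubsection{}
A motivic spectrum $E$ is \emph{rigid} if the presheaves $E^{p,q}(-)$ are rigid for all $p,q\in\Z$. Equivalently, all its bigraded homotopy sheaves are rigid. The full subcategory $\SH(k)_\rig$ of rigid spectra is stable and closed under colimits, retracts and Tate twists. Put $h=\langle1\rangle+\langle-1\rangle$.

\begin{thm}[Ananyevskiy--Druzhinin {\cite[Theorem 1.2]{AD}}]\label{thm:AD}
Let $F$ be a field, $E\in\SH(F)$, and $n$ an integer invertible in $F$. Assume that $nh$ annihilates $E$ if $\operatorname{char}F\neq2$, and that $n$ annihilates $E$ if $\operatorname{char}F=2$. Let $x$ be a closed point of a smooth $F$-variety $X$, with $\kappa(x)/F$ separable. Then $E^{p,q}(\mathcal O^h_{X,x})\to E^{p,q}(\kappa(x))$ is an isomorphism for all $p,q$.
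\end{thm}

\begin{cor}\label{cor:rigid}
Torsion spectra are rigid. If $\operatorname{char}k\neq2$, so are spectra annihilated by $h$, for example $\eta$-periodic spectra.
\end{cor}

\begin{proof}
Let $x$ be a point of $X\in\Sm_k$. Lift a separating transcendence basis of $\kappa(x)/k$ to $\mathcal O_{X,x}$. The lifts define a map to $\A^r$ that is smooth at $x$. Thus $\mathcal O^h_{X,x}$ is the henselization of a smooth $k(t_1,\dots,t_r)$-variety at a closed point with separable residue field. Theorem~\ref{thm:AD} now gives the second assertion. It also shows that $E/n$, which is annihilated by $n^2$, is rigid for every $E$ and every $n$ invertible in $k$. A torsion spectrum $E$ is a filtered colimit of the spectra $\Sigma^{-1}E/n$.
\end{proof}

Recall the splitting $E_\Q=E_\Q^+\oplus E_\Q^-$, where $\eta$ vanishes on the first summand and $h$ on the second. The first summand is the rational motive of $E$ \cite[\S16]{CD}.

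\begin{prop}\label{prop:sharp}
Suppose that $\operatorname{char}k=0$. Then $E\in\SH(k)$ is rigid if and only if $E^+_\Q=0$.
\end{prop}

\begin{proof}
The fiber of $E\to E_\Q^+$ is an extension of $E_\Q^-$ by a torsion spectrum, so it is rigid. It remains to show that a rigid homotopy module $M_*$ of $\Q$-vector spaces on which $\eta$ vanishes is zero. Such a module is a cycle module \cite{Deg}. Let $a\in M_n(K)$. The class $\{1+t\}\cdot a$ is defined near $t=0$ and vanishes at that point. By rigidity it vanishes over $K\{t\}$, hence over a finite extension of $K(t)$. By a transfer argument it vanishes over $K(t)$. Its residue at $t=-1$ is $a$, so $a=0$.
\end{proof}

\subsection{Full faithfulness}\label{ss:ff}

\begin{lem}\label{lem:loops}
For $Y$ in $\HH(k)_*$ or in $\SH^{S^1}(k)$, there is a natural map $\Omega_t\rho Y\to\rho\Omega_\T Y$. It is an equivalence if $Y$ is rigid.
\end{lem}

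\begin{proof}
Nisnevich excision and passage to the limit give
\[
(\Omega_\T Y)(K)=\Fib\bigl(Y(K[t])\to Y(K[t^{\pm1}])\bigr)\xrightarrow{\ \sim\ }\Fib\bigl(Y(K\{t\})\to Y(K\lt)\bigr),
\]
naturally in $K$ and $Y$. The required map is induced by $Y(K)\to Y(K\{t\})$. The latter is a section of restriction to the closed point, so it is an equivalence when $Y$ is rigid.
\end{proof}

\begin{thm}\label{thm:ff}
Restriction to fields defines fully faithful functors
\[
\rho\colon\SH(k)_\rig\to\Lau(k,\Spc_*)\qquad\text{and}\qquad\rho\colon\SH(k)_\rig\to\Lau(k,\Spt).
\]
\end{thm}

\begin{proof}
Let $\mathcal R\subset\HH(k)_*$ be the full subcategory spanned by the spaces $\Omega_\T^\infty E$ with $E$ rigid. It is stable under $\Omega_\T$, and its objects are both rigid and simple. By Corollary~\ref{cor:maps}(ii), the functor $\rho\colon\mathcal R\to\Fun(\Fld_k,\Spc_*)$ is fully faithful. By Lemma~\ref{lem:loops}, it intertwines $\Omega_\T$ and $\Omega_t$. It therefore induces a fully faithful functor
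\[
\lim\bigl(\cdots\xrightarrow{\Omega_\T}\mathcal R\xrightarrow{\Omega_\T}\mathcal R\bigr)\longrightarrow\Lau(k,\Spc_*).
\]
The source is a full subcategory of $\SH(k)=\lim(\HH(k)_*,\Omega_\T)$, and it contains $\SH(k)_\rig$. For the second functor, use $\SH(k)=\lim(\SH^{S^1}(k),\Omega_\T)$, the objects $\omega^\infty E$, and Corollary~\ref{cor:maps}(iii).
\end{proof}

\subsection{The essential image}\label{ss:image}

\begin{lem}\label{lem:lift}
Let $X$ be a functor from $\Fld_k$ to pointed simply connected spaces (resp.\ to spectra). Suppose that $\pi_iX\simeq\rho A_i$ for all $i$, with $A_i$ a rigid strictly $\A^1$-invariant sheaf. Then $X\simeq\rho Y$ for a rigid pointed simply connected motivic space (resp.\ a rigid motivic $S^1$-spectrum) $Y$ with homotopy sheaves $A_i$.
\end{lem}

\begin{proof}
Consider first the case of spaces. Since $X$ is pointed and simply connected, its Postnikov tower in $\Fun(\Fld_k,\Spc_*)$ is principal: $\tau_{\leq i}X$ is the fiber of a pointed map
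\[
\tau_{\leq i-1}X\to K(\pi_iX,i+1)\simeq\rho K(A_i,i+1).
\]
Suppose inductively that $\tau_{\leq i-1}X\simeq\rho Y_{i-1}$, where $Y_{i-1}$ is a pointed simply connected motivic space with homotopy sheaves $A_2,\dots,A_{i-1}$. Its stalks have the stalks of these sheaves as homotopy groups, so $Y_{i-1}$ is rigid. By Corollary~\ref{cor:maps}(ii), the map above is the restriction of a pointed map $Y_{i-1}\to K(A_i,i+1)$. Let $Y_i$ be its fiber. By \ref{par:simple}, the limit $Y=\lim Y_i$ has the required properties.

For spectra, the same argument with Corollary~\ref{cor:maps}(iii) lifts each $\tau_{\geq a}X$ to a rigid $Y^a\in\SH^{S^1}(k)$. By that corollary again, the maps $\tau_{\geq a}X\to\tau_{\geq a-1}X$ lift to maps $Y^a\to Y^{a-1}$. For $i\geq a$ these induce isomorphisms on $\pi_i$ over fields, hence on all stalks by rigidity. Take $Y=\colim Y^a$.
\end{proof}

\subsubsection{}
Call a functor $\Fld_k\to\Ab$ \emph{admissible} if it is isomorphic to $\rho A$ for a strictly $\A^1$-invariant sheaf $A$ such that $A_{-c}$ is rigid for all $c\geq0$.

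\begin{thm}\label{thm:image}\leavevmode
\begin{enumerate}
\item[(i)] An object $(X_n)\in\Lau(k,\Spc_*)$ comes from a connective rigid spectrum if and only if, for $n\geq2$, the functor $X_n$ has $(n-1)$-connected values and admissible homotopy groups.
\item[(ii)] An object $(X_n)\in\Lau(k,\Spt)$ comes from a rigid spectrum if and only if all $\pi_iX_n$ are admissible.
\end{enumerate}
\end{thm}

\begin{proof}
The $i$-th homotopy sheaf of $\omega^\infty\Sigma_\T^nE$ is the degree $n$ part of the homotopy module $\pi_{i-n}(E)_*$. Its contractions are the lower degree parts of the same module. The conditions are therefore necessary.

Conversely, let $(X_n)$ satisfy the conditions in (i). For $n\geq2$, Lemma~\ref{lem:lift} provides a rigid pointed $(n-1)$-connected motivic space $Y_n$ with $\rho Y_n\simeq X_n$, whose homotopy sheaves have rigid contractions. By (M2), the space $\Omega_\T Y_{n+1}$ is simply connected and rigid. Lemma~\ref{lem:loops} gives
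\[
\rho Y_n\simeq X_n\simeq\Omega_tX_{n+1}\simeq\rho\Omega_\T Y_{n+1}.
\]
By Corollary~\ref{cor:maps}(ii), $\rho$ is fully faithful on rigid pointed simply connected motivic spaces. The displayed equivalence therefore lifts to an equivalence $Y_n\simeq\Omega_\T Y_{n+1}$. A sequential limit is unchanged by omitting finitely many terms, so we have obtained a motivic spectrum $E$. Each of its bigraded homotopy sheaves is a contraction of a homotopy sheaf of some $Y_n$:
\[
\pi_i(E)_j\simeq(\pi_{i+n}Y_n)_{j-n}\qquad(n\gg0).
\]
Hence $E$ is rigid and connective, and $\rho E\simeq(X_n)$ by construction. The proof of (ii) is the same, using the stable cases of Lemma~\ref{lem:lift} and Corollary~\ref{cor:maps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Full faithfulness follows from Corollary~\ref{cor:rigid} and Theorem~\ref{thm:ff}. The homotopy groups of $\rho E$ are of cycle type when $E$ is torsion. Conversely, a functor of cycle type is the restriction of a torsion sheaf, and it is admissible by Corollary~\ref{cor:rigid}. Contractions of torsion sheaves are torsion, so the spectrum constructed in Theorem~\ref{thm:image} is then torsion.
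\end{proof}

\section{Applications}\label{sec:applications}

In \S\ref{ss:modules} we treat morphisms and extensions of homotopy modules. In \S\ref{ss:operations} we show that cohomology operations with finite coefficients can be constructed on fields. In \S\ref{ss:BG} we prove that classifying stacks are movable, which yields results with integral coefficients.

\subsection{Homotopy modules}\label{ss:modules}

\begin{cor}\label{cor:ext}
Let $A$ be a rigid Nisnevich sheaf of abelian groups on $\Sm_k$, and let $B$ be strictly $\A^1$-invariant. Then, for all $i\geq0$,
\[
\Ext^i_\nis(A,B)\simeq\Ext^i_{\Fun(\Fld_k,\Ab)}(\rho A,\rho B).
\]
\end{cor}

\begin{proof}
Both sides are homotopy groups of spaces of maps between presheaves of modules over the Eilenberg--Mac Lane spectrum $H\Z\in\Spt$. The bar resolution expresses these as totalizations of spaces of maps of presheaves of spectra, with sources $H\Z^{\otimes m}\otimes A$ and target a shift of $R\Gamma(-,B)$. The sources are rigid, so Corollary~\ref{cor:maps}(iii) applies.
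\end{proof}

\begin{cor}
Let $M_*$ and $N_*$ be homotopy modules, with $M_*$ torsion. Let $f_n\colon\rho M_n\to\rho N_n$, $n\in\Z$, be natural homomorphisms that commute with the residues from $K\lt$ to $K$. Then the $f_n$ extend uniquely to a morphism of homotopy modules. In particular, they commute with all transfers, all residues, and the action of Milnor--Witt $K$-theory.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:ext}, each $f_n$ extends uniquely to a morphism of sheaves. The residue $M_{n+1}(K\lt)\to M_n(K)$ is surjective, so the hypothesis implies that $(f_{n+1})_{-1}$ and $f_n$ agree on fields. By uniqueness they are equal.
\end{proof}

\subsection{Cohomology operations}\label{ss:operations}

The next result has no rigidity assumption on $E$. It applies, for example, to the spaces $\Omega^\infty_\T\Sigma^n_\T E$, $n\geq1$, of the sphere spectrum, of algebraic cobordism, and of motivic cohomology.

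\begin{cor}
Let $E\in\SH(k)$ be such that $X=\Omega_\T^\infty E$ is connected. Let $F\in\SH^{S^1}(k)$, and let $n$ be invertible in $k$. Then
\[
\Maps\bigl(X,\Omega^\infty(F/n)\bigr)\simeq\Maps\bigl(\rho X,\rho\,\Omega^\infty(F/n)\bigr).
\]
\end{cor}

\begin{proof}
Let $\mathcal O$ be the henselization of a smooth $k$-scheme at a point, with residue field $\kappa$. As $\kappa/k$ is separably generated, $\mathcal O\to\kappa$ has a section. Hence $X(\mathcal O)\simeq X(\kappa)\times Z$ for a connected infinite loop space $Z$. Since $E/n$ is rigid, the homotopy groups of $Z$ are uniquely $n$-divisible, and so the reduced $\Z/n$-homology of $Z$ vanishes. The presheaf of spectra $\Sigma^\infty_+X/n$ is therefore rigid. Apply Corollary~\ref{cor:maps}(iii), using $\Maps(M,F/n)\simeq\Maps(\Sigma^{-1}M/n,F)$.
\end{proof}

\subsection{Higher cohomological invariants}\label{ss:BG}

\subsubsection{}
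Let $G$ be a smooth affine algebraic group over $k$, and let $BG$ be the presheaf of groupoids of $G$-torsors. Let $\mathrm{Tors}(G)$ be the category of pairs $(K,P)$, with $K\in\Fld_k$ and $P$ a $G$-torsor over $K$. A morphism $(K,P)\to(L,Q)$ is an embedding $K\to L$ together with an isomorphism $P_L\simeq Q$. The limit of $(K,P)\mapsto A(K)$ is Serre's group of invariants of $G$ with values in $A$.

\begin{thm}\label{thm:BG}
The presheaf $BG$ is movable. Consequently, for $A$ strictly $\A^1$-invariant and $n\geq0$,
\[
H^n_\nis(BG,A)\simeq{\lim_{\mathrm{Tors}(G)}}^{\!\!n}\,A(K).
\]
In particular, $\mathrm{CH}^n(BG)\simeq\lim^n_{\mathrm{Tors}(G)}K^M_n(K)$.
\end{thm}

\begin{proof}
Let $P$ be a torsor over $T$. The space $\Phi(T,P)$ is the classifying space of the category $\mathcal C(T)$ of triples consisting of a finitely generated subfield $K\subset\mathcal O(T)$, a torsor $Q$ over $K$, and an isomorphism $Q_T\simeq P$.

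Embed $G$ in $\mathrm{GL}_r$, let $V\supset\mathrm{GL}_r$ be the representation of $G$ on $r\times r$ matrices by multiplication, and put $Z=\mathrm{GL}_r/G$. For a torsor $Q$, let $V_Q$ be the associated vector bundle. Its open subscheme $(\mathrm{GL}_r)_Q$ maps to $Z$, dominantly on each fiber. On this subscheme, $Q$ is canonically isomorphic to the pullback of the torsor $\mathrm{GL}_r\to Z$.

Take $W=V_P$, with its zero section. The preimage in $W$ of a dense affine open subscheme of $Z$ meets every fiber. Zariski-locally on $T$, it therefore contains $W[1/f]$ for a primitive function $f$. Lemma~\ref{lem:generic-point} gives, for each $(K,Q)\in\mathcal C(T)$, inclusions of subfields of $\mathcal O(W^\circ)$
\[
K\subset k(V_Q)\supset k(Z).
\]
They are compatible with the torsors and natural in $(K,Q)$. Thus $\mathcal C(T)\to\mathcal C(W^\circ)$ is connected by natural transformations to a constant functor. This proves movability.

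Now apply Proposition~\ref{prop:criterion} to $Y=K(A,n)$. The category of elements of $\rho BG$ is $\mathrm{Tors}(G)$, so $\pi_0\Maps(\rho BG,\rho Y)$ is the stated derived limit. For the last assertion, $BG$ is motivically equivalent to the colimit of Totaro's approximations \cite{Tot}, \cite[\S4.2]{MV}. On these the groups $H^i(-,K^M_n)$ stabilize, and $H^n(-,K_n^M)=\mathrm{CH}^n$ \cite{Rost}.
\end{proof}

\begin{cor}\label{cor:cellular}
Suppose that $\operatorname{char}k=0$. Let $E\in\SH(k)$ be cellular, that is, in the localizing subcategory generated by the motivic spheres. Then, for every $F\in\SH^{S^1}(k)$,
\[
\Maps(\omega^\infty E,F)\simeq\Maps(\rho\,\omega^\infty E,\rho F).
\]
\end{cor}

\begin{proof}
Let $\mathcal G$ be the class of presheaves of spectra $M$ such that $\Maps(M,F)\to\Maps(\rho M,\rho F)$ is an equivalence for all $F$. It is closed under colimits, shifts, retracts and Nisnevich-local equivalences. It contains the rigid presheaves, and by Theorem~\ref{thm:BG} it contains $\Sigma^\infty_+BG$ for all $G$.

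On affine schemes, connective algebraic $K$-theory is obtained from the groupoid of vector bundles by Segal's construction. It is thus built locally, by colimits and shifts, from the presheaves $\Sigma^\infty_+BG$ with $G$ a product of general linear groups. So it belongs to $\mathcal G$. The complexes $\Q(q)$, $q\geq0$, are shifts of retracts of rational $K$-theory \cite[\S14, \S16]{CD}, and hence also belong to $\mathcal G$.

The functor $\omega^\infty$ preserves colimits. It takes the rational motive of a sphere to a shift of some $\Q(q)$ with $q\geq0$, or to zero. Therefore $\omega^\infty E^+_\Q\in\mathcal G$. The fiber of $E\to E_\Q^+$ is rigid by Proposition~\ref{prop:sharp}, and so $\omega^\infty E\in\mathcal G$.
\end{proof}

\end{document}
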